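\documentclass{amsart}

\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Conv}[equation]{Convention}
\newtheorem{Rem}[equation]{Remark}

\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Idem}{Idem}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\MMod}{\text{-}\mathrm{Mod}}
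\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\unit}{\mathbf{1}}

\begin{document}

\title[Separable extensions and the telescope conjecture]{The separable extensions of a derived category\\ and the telescope conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that commutative separable rings in the derived category of a quasi-compact and quasi-separated scheme are $h$-locally products of smashing localizations, and that all separable rings are Azumaya over commutative ones. We deduce that separated \'etale morphisms give exactly the finitely presented commutative separable rings, and that Neeman's noetherian classification extends to a scheme if and only if the telescope conjecture holds there.
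\end{abstract}

\subjclass[2020]{14F08, 14F20, 18G80}
\keywords{Separable extension, \'etale, $h$-topology, telescope conjecture, Azumaya algebra}

\maketitle

\section{Introduction}

The aim of this paper is to describe the separable rings in the derived category $\D(X)=\D^{\mathrm{qcoh}}(X)$ of an arbitrary quasi-compact and quasi-separated scheme~$X$.

Balmer \cite[Thm.\,3.5]{Bal16} proved that a separated \'etale morphism $f:V\to X$ exhibits $\D(V)$ as the category of modules over the commutative separable ring $f_*\cO_V$ in~$\D(X)$. He asked whether these are essentially all the commutative separable rings, or \emph{tt-rings}, in $\D(X)$; see \cite[Rem.\,3.8]{Bal16}. For noetherian~$X$, Neeman \cite[Thm.\,7.10]{Nee18} showed that every tt-ring is $f_*E$ for such an~$f$ and a finite localization $E$ of~$\cO_V$. Let us call these tt-rings \emph{standard}. For general~$X$, Naumann and Pol \cite{NP24} treated the tt-rings which are perfect complexes. Ramzi \cite{Ram23} took up noncommutative separable rings, and showed that their centres are separable when they are almost perfect over a connective base.

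We assume neither that $X$ is noetherian nor that the ring is small, and prove:
\begin{enumerate}[(a)]
\item Every tt-ring becomes a finite product of smashing localizations on an $h$-cover of~$X$, and this property characterizes tt-rings (Theorem~\ref{thm:structure}).
\item The centre of every separable ring is a tt-ring, over which the ring is Azumaya (Theorem~\ref{thm:structure} again).
\item Balmer's theorem has an exact converse: $V\mapsto f_*\cO_V$ is an anti-equivalence from separated \'etale $X$-schemes to finitely presented tt-rings (Theorem~\ref{thm:fp}).
\item All tt-rings in $\D(X)$ are standard if and only if $X$ satisfies the telescope conjecture (Corollary~\ref{cor:TC}). This comes from a criterion for an individual tt-ring to be standard (Theorem~\ref{thm:standard}).
\item In general the answer to Balmer's question is negative, even if $E$ is allowed to be any smashing localization of~$\cO_V$ (Theorem~\ref{thm:example}).
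\end{enumerate}
Smashing localizations are themselves tt-rings, and we take them as given. We do not attempt to classify them; their lattice need not even be spatial~\cite{BH26}. Neeman's theorem is not used below, and is a special case of~(d).

The short final section removes a compactness hypothesis from the other theorem of~\cite{Bal16}, the separable Neeman-Thomason theorem.

\section{Smashing reminder}
\label{se:reminder}

\begin{Conv}
\label{conv}
Schemes are quasi-compact and quasi-separated. Functors on $\D(X)$ are derived, but fibre products of schemes are not. We write $M_T$ or $M_R$ for the pullback of $M\in\D(X)$ to an $X$-scheme $T$ or $\Spec R$. The \emph{fibres} of $M$ are the $M_{k(x)}$ for $x\in X$. A \emph{ring} in $\D(X)$ is a monoid in this tensor triangulated category. It is \emph{separable} if its multiplication has a bimodule section~\cite{Bal11}.

We also use the $\infty$-category underlying $\D(X)$. By \cite[Thms.\,A and B]{Ram23}, a separable ring lifts to a separable $\bbE_1$-algebra with the same homotopy category of modules. A tt-ring has a unique $\bbE_d$-structure for each $1\le d\le\infty$, and its space of algebra maps to a homotopy commutative algebra is the set of ring maps.

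Let $\Idem(C)$ denote the set of idempotents of $\Hom(\unit,C)$. If $C$ is an $\bbE_2$-algebra, this is therefore the space of algebra maps $\unit\times\unit\to C$. So $\Idem$ preserves limits of $\bbE_2$-algebras. It preserves filtered colimits since $\unit$ is compact. We write $eC$ for the factor of $C$ cut out by a central idempotent~$e$.
\end{Conv}

The \emph{support} of a ring $C$ is the set $\supp C=\{x\in X\mid C_{k(x)}\neq0\}$. Note that $k(x)$ is a filtered colimit of coordinate rings of finitely presented, locally closed, affine subschemes containing~$x$.

\begin{Lem}
\label{lem:fibres}
Let $C$ be a ring in $\D(X)$.
\begin{enumerate}[\rm(a)]
\item An idempotent of $C$ which vanishes in every fibre is zero. In particular, $C=0$ if $\supp C=\varnothing$.
\item The set $\supp C$ is closed in the constructible topology.
\item If $C$ is an $\bbE_1$-algebra, a compact $C$-module with zero fibres is zero.
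\end{enumerate}
\end{Lem}

\begin{proof}
A morphism from a perfect complex to any object of $\D(X)$ which vanishes in every fibre is $\otimes$-nilpotent \cite[Thm.\,3.6]{Tho97}. This gives~(a). If the unit of $C$ vanishes over $k(x)$, it does so over a finitely presented locally closed subscheme containing~$x$, whence~(b). For (c), apply (a) to the internal endomorphism ring of the module, whose formation commutes with pullback by compactness.
\end{proof}

Fibres do not detect arbitrary objects, but finite stratifications do.

\begin{Lem}
\label{lem:strata}
Let $X$ be the union of finitely many finitely presented locally closed subschemes~$Y_i$. If $M\in\D(X)$ and $M_{Y_i}=0$ for all~$i$, then $M=0$.
\end{Lem}

\begin{proof}
We may assume $X=\Spec R$ and $Y_i=\Spec (R/J_i)[1/g_i]$. Let $F\subset R$ be a finite set containing the $g_i$ and generators of the~$J_i$. For any $r\in R$, a nonzero complex remains nonzero either after inverting $r$ or after taking the cone of~$r$. So if $M\ne0$, there is a partition $F=F_0\sqcup F_1$ with $M\otimes K\neq0$, where $K$ is the Koszul complex on $F_0$ with $F_1$ inverted. Since $K\ne0$, some prime contains $F_0$ and avoids~$F_1$. It lies in some~$Y_i$, and then the finitely many homology modules of $K$ are modules over $\cO(Y_i)$. Hence $M_{Y_i}\neq0$.
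\end{proof}

A ring $E$ is \emph{idempotent} if $E\otimes E\to E$ is an isomorphism. Such rings are tt-rings, and they correspond to smashing $\otimes$-ideals via $E\mapsto\Ker(E\otimes-)$. Write $E\le E'$ if there is a ring map $E'\to E$. This makes idempotent rings a distributive lattice, and pullback is a lattice homomorphism. The meet is $E\otimes E'$, and the join $E\vee E'$ corresponds to the intersection of the two ideals. See \cite[\S\,3]{BF11} and \cite[Thm.\,5.5]{BKS20}.

Call $W\subseteq X$ \emph{pro-open} if it is an intersection of quasi-compact opens, or equivalently if it is closed in the constructible topology and stable under generization. Set
\[
\cO_W=\colim_{j:U\hookrightarrow X}\,j_*\cO_U,
\]
where $U$ runs over the quasi-compact opens containing~$W$. This is an idempotent ring with support~$W$, whose ideal is generated by the perfect complexes supported outside~$W$. The map $W\mapsto\cO_W$ is a lattice homomorphism compatible with pullback. We call the idempotent rings $\cO_W$ \emph{finite}. They account for all the compactly generated smashing $\otimes$-ideals; see \cite{Tho97} and \cite[\S\,5]{BF11}. Lemma~\ref{lem:fibres}\,(c), applied to $E\otimes P$ with $P$ perfect and supported outside~$W$, shows for idempotent $E$ that
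\begin{equation}
\label{eq:leq}
\supp E\subseteq W\quad\Longrightarrow\quad E\le\cO_W.
\end{equation}

\begin{Def}
The scheme $X$ \emph{satisfies the telescope conjecture} if every idempotent ring in $\D(X)$ is finite.
\end{Def}

This holds if $X$ is noetherian \cite{Nee92,AJS04}, or merely has noetherian local rings \cite[Thm.\,4.9]{HHZ21}. It fails in general~\cite{Kel94}. Hrbek \cite{Hrb23} gives a local criterion and more examples of both kinds.

An \emph{$h$-cover} is a finitely presented morphism $X'\to X$ such that every map to $X$ from the spectrum of a valuation ring lifts to $X'$ after an extension of valuation rings. If $X$ is affine, an $h$-cover can be refined by a finite open cover of a proper surjective $X$-scheme of finite presentation \cite[Thm.\,3.12]{Ryd10}.

An $\bbE_\infty$-algebra $R'$ over $R$ is \emph{descendable} if the thick $\otimes$-ideal it generates contains~$R$. Equivalently, $I^{\otimes m}\to R$ is zero for some~$m$, where $I$ is the homotopy fibre of $R\to R'$. In that case $\D(R)$ is the limit of the categories of modules over the derived tensor powers of~$R'$; see \cite[\S\,3.3]{Mat16}. Bhatt and Scholze proved that $h$-covers of noetherian schemes are descendable \cite[Prop.\,11.25]{BS17}. We need to drop the noetherian hypothesis.

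\begin{Lem}
\label{lem:descendable}
If $\Spec R'\to\Spec R$ is an $h$-cover, then $R'$ is descendable over~$R$. In particular, pullback along any $h$-cover is conservative.
\end{Lem}

\begin{proof}
By \cite[proof of Lem.\,2.12]{BS17} there is an $h$-cover of noetherian rings $R_0\to R_0'$ such that $R'=\pi_0S$, where $S$ is the derived tensor product $R\otimes_{R_0}R'_0$. The algebra $S$ is descendable by base change. Let $I$ be the homotopy fibre of $R\to S$, choose $m$ such that $I^{\otimes m}\to R$ is zero, and let $I'$ be the homotopy fibre of $R\to\tau_{\le m}S$. Both $I$ and $I'$ lie in homological degrees $\ge-1$, and the cone of $I\to I'$ lies in degrees $\ge m+1$. So the cone of $I^{\otimes m}\to I'^{\otimes m}$ lies in degrees $\ge2$ and has no nonzero map to~$R$. Hence $I'^{\otimes m}\to R$ is zero and $\tau_{\le m}S$ is descendable. Finally, $\tau_{\le m}S$ is a finite extension of shifted $R'$-modules, so it lies in the thick $\otimes$-ideal generated by~$R'$.
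\end{proof}

\begin{Lem}
\label{lem:descent}
Let $X'\to X$ be an $h$-cover.
\begin{enumerate}[\rm(a)]
\item If $Z$ is an $\bbE_2$-algebra in $\D(X)$ with fibres concentrated in degree zero, then $\Idem(Z)$ is the equalizer of $\Idem(Z_{X'})\rightrightarrows\Idem(Z_{X'\times_XX'})$.
\item If $E$ is an idempotent ring in $\D(X)$ and $E_{X'}$ is finite, then $E$ is finite.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) By Lemma~\ref{lem:fibres}\,(a), pullback along a surjection is injective on idempotents. With Zariski descent, this reduces us to $X=\Spec R$ and $X'=\Spec R'$. Let $S$ be the derived tensor product $R'\otimes_RR'$. By Lemma~\ref{lem:descendable}, $\Idem(Z)$ is the equalizer of $\Idem(Z\otimes R')\rightrightarrows\Idem(Z\otimes S)$. The map $Z\otimes S\to Z\otimes\pi_0S$ induces an isomorphism on $\pi_0$ of every fibre over~$X$. So it is injective on idempotents, again by Lemma~\ref{lem:fibres}\,(a).

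(b) Every pair of points of $X$ related by specialization lifts to such a pair in~$X'$. So $W=\supp E$ is stable under generization, hence pro-open. The map $\cO_W\to E$ of \eqref{eq:leq} becomes an isomorphism on~$X'$, and is therefore one.
\end{proof}

\section{Separable extensions and the $h$-topology}
\label{se:h}

Let $A$ be a separable ring in $\D(X)$ and put $B=A\otimes A\op$. As a $B$-module, $A$ is the summand $B\varepsilon$ of $B$ given by a separability idempotent~$\varepsilon$. The \emph{centre} of $A$ is the internal endomorphism ring $Z=\End_B(A)$. It is an $\bbE_2$-algebra, and $A$ is an algebra over it \cite[\S\,5.3]{Lur17}. Since $A$ is a summand of~$B$, the map $Z\to A$ has a $Z$-linear retraction, and the formation of $Z$ commutes with pullback and with completion. Idempotents of $Z$ correspond to decompositions of $A$ as a product of two separable rings. If $A$ is commutative then $Z=A$.

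An algebra $A$ over an $\bbE_\infty$-algebra $Z$ is \emph{Azumaya} if it is dualizable over~$Z$, the functor $A\otimes_Z-$ is conservative, and $A\otimes_ZA\op\to\End_Z(A)$ is an isomorphism.

\begin{Thm}
\label{thm:structure}
Let $X$ be a quasi-compact and quasi-separated scheme, and let $A$ be a separable ring in $\D(X)$ with centre~$Z$.
\begin{enumerate}[\rm(a)]
\item There is an $h$-cover $X'\to X$ such that $Z_{X'}$ is a finite product of idempotent rings.
\item The ring $Z$ is a tt-ring, and $A$ is an Azumaya $Z$-algebra whose unit has a $Z$-linear retraction.
\end{enumerate}
Conversely, every $\bbE_2$-algebra $Z$ with property {\rm(a)} is a tt-ring, and every algebra $A$ with property {\rm(b)} over some tt-ring $Z$ is separable in~$\D(X)$.
\end{Thm}

We proceed from fields to valuation rings, and from there to general schemes.

\begin{Exa}
\label{exa:field}
Let $k$ be an algebraically closed field. A separable ring in $\D(k)$ is a graded algebra whose underlying algebra is separable, hence a finite product of matrix algebras. The ordinary centre is graded, reduced and finite-dimensional, so it lies in degree zero. As cocharacters of $\mathrm{PGL}_r$ lift to $\mathrm{GL}_r$, we get
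\[
A=\prod_{i=1}^n\End(P_i),\qquad B=\prod_{i,j}\End(P_i\otimes P_j^\vee),\qquad Z=k^n
\]
for nonzero finite-dimensional graded vector spaces~$P_i$.
\end{Exa}

For general $X$, the fibres of $Z$ are thus finite \'etale algebras in degree zero. We say that $A$ has \emph{degree $\le1$} if they all have dimension $\le1$. We say that $A$ is \emph{split} if it is a finite product of rings of degree $\le1$.

\begin{Lem}
\label{lem:degree}
Let $A$ be a separable ring in $\D(X)$.
\begin{enumerate}[\rm(a)]
\item If $A$ has degree $\le1$, then $Z$ is an idempotent ring.
\item Let $R=\colim R_\lambda$ be a filtered colimit of rings over~$X$. If $A_R$ has degree $\le1$, or is split, then the same holds for some~$A_{R_\lambda}$.
\end{enumerate}
\end{Lem}

\begin{proof}
The functor $\Phi=A\otimes_Z-:Z\MMod\to B\MMod$ has the right adjoint $\Psi=\Hom_B(A,-)$. Since $A$ is a summand of~$B$, the functor $\Psi$ is $\D(X)$-linear and preserves colimits, and $\Phi$ is fully faithful. So the cone $L$ of $\Phi\Psi\to\mathrm{Id}$ is a $\D(X)$-linear smashing localization of $B\MMod$. The object $B'=LB\cong\End_B(LB)$ is a ring, its formation commutes with pullback, and it vanishes exactly when $\Phi$ is an equivalence. In Example~\ref{exa:field}, $B'$ is the product of the factors of $B$ with $i\ne j$. By Lemma~\ref{lem:fibres}\,(a), $A$ has degree $\le1$ if and only if $B'=0$. Idempotents and the vanishing of a ring both descend to a stage of a filtered colimit, so (b) follows.

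If $B'=0$, the equivalence $\Phi$ identifies the colimit-preserving $\D(X)$-linear endofunctors of the two categories. That is, it identifies $Z$-bimodules with $B$-bimodules, sending $Z$ to~$B$. The ring $B$ is separable, hence compact as a bimodule. So the cone of $Z\otimes Z\op\to Z$ is a compact $Z$-bimodule. Its fibres vanish, and Lemma~\ref{lem:fibres}\,(c) gives~(a).
\end{proof}

The next lemma is a special case of the classification of Bazzoni and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{BSt17}. We include the short argument.

\begin{Lem}
\label{lem:rank-one}
Let $R$ be a valuation ring of rank one, with fraction field $K$ and residue field~$k$. Let $t\neq0$ be a nonunit, and let $E$ be an idempotent ring in $\D(R)$ with full support. Then the derived $t$-adic completion of $E$ is $\hat R$ or~$k$.
\end{Lem}

\begin{proof}
Let $H=H_*(E)$. As $R$ has weak dimension one, the K\"unneth sequence shows that multiplication from the underived tensor product $H\otimes_R H$ to $H$ is injective, with cokernel a shift of $\Tor_1(H,H)$. It is also surjective, so $\Tor_1(H,H)=0$. For $h$ of nonzero degree, $h\otimes1$ and $1\otimes h$ are equal and lie in different summands, so $h=0$. Thus $E=H$ is an ordinary ring.

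Let $J$ be the annihilator of a nonzero torsion element. Then $J/J^2=\Tor_1(R/J,R/J)$ embeds in $\Tor_1(H,H)=0$, so $J$ is the maximal ideal. The torsion submodule $T$ is therefore a $k$-vector space. The flat algebra $H/T$ lies between $R$ and~$K$, so it equals one of them. Since $H\otimes k=k$, either $H=R$, or $T=k$ and $H/T=K$.
\end{proof}

\begin{Prop}
\label{prop:valuation}
Let $R$ be a valuation ring with algebraically closed fraction field. Then every separable ring $A$ in $\D(R)$ is split.
\end{Prop}

\begin{proof}
We first reduce to rank one, following the method of Bhatt and Mathew~\cite{BM21}. For primes $\gp\subseteq\gq$, the ring $(R/\gp)_\gq$ is again a valuation ring with algebraically closed fraction field. Suppose that $A$ is not split. By Lemma~\ref{lem:degree}\,(b) and Zorn's lemma, there is a minimal interval of primes $[\gp,\gq]$ such that $A$ is not split over $(R/\gp)_\gq$. Replace $R$ by this ring. It is not a field, by Example~\ref{exa:field}.

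Suppose that $R$ has a prime $\gp$ which is neither zero nor maximal. Then $A$ is split over $R_\gp$ and over $R/\gp$. The homotopy pullback $R=R_\gp\times_{k(\gp)}R/\gp$ gives
\[
\Idem(Z)=\Idem(Z_{R_\gp})\times_{\Idem(Z_{k(\gp)})}\Idem(Z_{R/\gp}).
\]
In each of the two splittings, the idempotents which are nonzero at $\gp$ map bijectively to the primitive idempotents of $Z_{k(\gp)}$. Match them accordingly, and pair each remaining idempotent with zero. This splits~$A$, a contradiction. So $R$ has rank one. We take $K$, $k$ and $t$ as in Lemma~\ref{lem:rank-one}, and denote derived $t$-adic completion by a hat.

The field $k$ is a filtered colimit of quotients of $R/t^m$ by principal nilpotent ideals, and these are $h$-covers. By Lemma~\ref{lem:descent}\,(a),
\[
\Idem(\hat Z)=\lim_m\Idem(Z_{R/t^m})=\Idem(Z_k).
\]
Let $e_1,\dots,e_n$ be the primitive idempotents of $\hat Z$, and put $Z_i=e_i\hat Z$ and $A_i=e_i\hat A$. By Lemma~\ref{lem:degree}\,(a), $Z_i\otimes R/t$ is idempotent in $\D(R/t)$. The homotopy pullback $Z_i\times_{Z_i[1/t]}K$ is then idempotent in $\D(R)$, as one checks over $R/t$ and over~$K$. It has full support and completion~$Z_i$. By Lemma~\ref{lem:rank-one}, each $Z_i$ is $\hat R$ or~$k$.

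Let $I=\{i\mid Z_i=\hat R\}$, and let $f_1,\dots,f_r$ be the primitive idempotents of~$Z_K$. For $i\in I$ the ring $Z_i[1/t]$ is a field, so exactly one idempotent $f_{\varphi(i)}$ maps to $1$ in it.

We claim that $\varphi$ is injective. Suppose that $\varphi(i)=\varphi(i')=j$ with $i\ne i'$, and let $C$ be the completion of $A_i\otimes A_{i'}\op$, a factor of~$\hat B$. Since $(e_i\otimes1)\varepsilon=(1\otimes e_i)\varepsilon$, we have $(e_i\otimes e_{i'})\varepsilon=0$. So the ring map $B_K\to C[1/t]$ kills $\varepsilon$, while it sends $f_j\otimes f_j$ to~$1$. By Example~\ref{exa:field} the factor $(f_j\otimes f_j)B_K$ is a simple algebra, in which $\varepsilon$ is nonzero. Hence $C[1/t]=0$. But the completion of $Z_i\otimes Z_{i'}$, which is $\hat R$, is a retract of~$C$. This contradiction proves the claim.

Now use the homotopy pullback $Z=\hat Z\times_{\hat Z[1/t]}Z_K$. The pairs
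\[
(e_i,f_{\varphi(i)})\ \text{ for }i\in I,\qquad (e_i,0)\ \text{ for }i\notin I,\qquad (0,f_j)\ \text{ for }j\notin\varphi(I)
\]
define orthogonal idempotents of $Z$ with sum~$1$. They split $A$ after all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
For (a), we may assume $X=\Spec R$. Consider the set $\Lambda$ of pairs consisting of a prime $\gp$ and a valuation ring of $k(\gp)$ containing $R/\gp$. For each $v\in\Lambda$, extend this valuation ring to a valuation ring $R_v$ of an algebraic closure. For $S\subseteq\Lambda$ put $R_S=\prod_{v\in S}R_v$.

If $\mathcal U$ is an ultrafilter on~$\Lambda$, the ultraproduct $\colim_{S\in\mathcal U}R_S$ is a valuation ring with algebraically closed fraction field. By Proposition~\ref{prop:valuation} and Lemma~\ref{lem:degree}\,(b), $A$ is split over $R_S$ for some $S\in\mathcal U$. Since this holds for every ultrafilter, $\Lambda$ is a finite disjoint union of such sets~$S$. So $A$ is split over $R_\Lambda$, hence over a finitely presented $R$-algebra $R'$ mapping to~$R_\Lambda$. Every map $R\to R_v$ factors through~$R'$, so $\Spec R'\to X$ is an $h$-cover. Lemma~\ref{lem:degree}\,(a) now gives~(a).

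Next, let $Z$ be any $\bbE_2$-algebra with property~(a). We descend separability by uniqueness of the separability idempotent, as in~\cite{NP24}. A commutative ring $Z$ with multiplication $\mu$ is separable if and only if there is $\delta\in\Idem(Z\otimes Z)$ such that $\mu(\delta)=1$ and $\mu:\delta(Z\otimes Z)\to Z$ is an isomorphism. If $\delta'$ is another such idempotent, then $\mu(\delta(1-\delta'))=0$, so $\delta=\delta\delta'$, and $\delta=\delta'$ by symmetry. Thus the idempotent $\delta$ of $Z_{X'}$ descends to $X$ by Lemma~\ref{lem:descent}\,(a). Both conditions on it can be checked on~$X'$. So $Z$ is a tt-ring.

This applies to the centre $Z$ of~$A$, whose $\bbE_2$-structure therefore extends to an $\bbE_\infty$-structure. We have $A\otimes_ZA\op=\delta B$. With the notation of the proof of Lemma~\ref{lem:degree}, the ring $\delta B'$ has zero fibres by Example~\ref{exa:field}, so it vanishes. Hence $\Phi$ is a $Z$-linear equivalence $Z\MMod\to\delta B\MMod$. It identifies the forgetful functor $\delta B\MMod\to Z\MMod$ with $A\otimes_Z-$. The forgetful functor has a $Z\MMod$-linear left adjoint, so $A$ is dualizable over~$Z$. Comparing the linear endomorphisms of the two functors gives $\delta B\cong\End_Z(A)$. As $Z$ is a retract of~$A$, this proves~(b).

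Finally, an Azumaya $Z$-algebra $A$ whose unit has a retraction is separable over~$Z$, by \cite[Thm.\,D]{Ram23}. If $Z$ is a tt-ring, then $A\otimes_ZA\op$ is a factor of $A\otimes A\op$, so $A$ is separable in~$\D(X)$.
\end{proof}

\begin{Rem}
Flat covers would not suffice in~(a). In characteristic $\neq2$, let $X$ be the quotient of $\Spec k[x,y]$ by $\pm1$, and let $f:V\to X$ be the \'etale map from the punctured plane. Suppose that $f_*\cO_V$ were split over a faithfully flat $\cO(X)$-algebra~$R'$. Then the double cover $V\to f(V)$ would become trivial, giving $k[x,y]\otimes R'\cong R'\times R'$. But $k[x,y]$ is not flat over~$\cO(X)$.
\end{Rem}

Just as \'etale morphisms have open image, tt-rings have a smashing one.

\begin{Cor}
\label{cor:image}
For every tt-ring $A$ in $\D(X)$ there is a unique idempotent ring $\im(A)$ such that $\Ker(A\otimes-)=\Ker(\im(A)\otimes-)$. Its formation commutes with pullback.
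\end{Cor}

\begin{proof}
An idempotent ring is determined by its kernel. The equality of kernels is inherited by the modules over any $\bbE_\infty$-algebra, since it can be tested on underlying objects. It can also be checked on a Zariski cover, or after a descendable extension. In particular it is stable under every pullback, and we may assume $X=\Spec R$.

Choose an affine $h$-cover $\Spec R'$ with $A_{R'}=\prod_iE_i$ and the $E_i$ idempotent. Then $\bigvee_iE_i$ solves the problem over~$R'$. By uniqueness, its two pullbacks to the derived tensor product $R'\otimes_RR'$ agree. Idempotent algebras form a poset, so this is a descent datum. It is effective by Lemma~\ref{lem:descendable}.
\end{proof}

\section{The converse of the \'etale theorem}
\label{se:converse}

Let $A$ be a tt-ring in $\D(X)$, with separability idempotent~$\delta$. For an $X$-scheme~$T$, let $A(T)$ be the set of ring maps $A_T\to\cO_T$. Sending $\alpha$ to $(\alpha\otimes1)(\delta)$ gives a bijection
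\begin{equation}
\label{eq:points}
A(T)\cong\{e\in\Idem(A_T)\mid \cO_T\to eA_T\text{ is an isomorphism}\};
\end{equation}
compare \cite[\S\,2]{Bal14}. If $\bar x$ is a geometric point of~$X$, then $A_{\bar x}$ is the algebra of functions on the finite set~$A(\bar x)$.

Let $A^{[d]}$ be the factor of $A^{\otimes d}$ cut out by $\prod_{i<j}(1-\delta_{ij})$. Its geometric points are the $d$-tuples of distinct points of~$A$. These tt-rings form Balmer's splitting tower~\cite{Bal14}. If $A=E_1\times\dots\times E_n$ with the $E_i$ idempotent, then
\begin{equation}
\label{eq:sigma}
\im(A^{[d]})=\sigma_d(E_1,\dots,E_n):=\bigvee_{|S|=d}\ \bigotimes_{i\in S}E_i,
\end{equation}
where $S$ runs over subsets of $\{1,\dots,n\}$.

\begin{Def}
A tt-ring $A$ is \emph{standard} if $A\cong f_*\cO_W$ for a separated \'etale morphism $f:V\to X$ and a pro-open subset $W\subseteq V$. By \cite[Thm.\,3.5]{Bal16}, $A\MMod$ is then the finite localization of $\D(V)$ away from $V\smallsetminus W$.
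\end{Def}

\begin{Thm}
\label{thm:standard}
Let $X$ be a quasi-compact and quasi-separated scheme. For a tt-ring $A$ in $\D(X)$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $A$ is standard.
\item On some $h$-cover, $A$ becomes a finite product of finite idempotent rings.
\item For every $d\ge1$, the smashing ideal $\Ker(A^{[d]}\otimes-)$ is generated by perfect complexes; that is, $\im(A^{[d]})$ is finite.
\end{enumerate}
\end{Thm}

\begin{Lem}
\label{lem:generize}
Let $E$ be an idempotent ring in $\D(X)$. Suppose that for each $x\in\supp E$ there is a finitely generated proper ideal $J\subset\cO_{X,x}$ such that $E$ pulls back to the unit over $\cO_{X,x}/J$. Then $\supp E$ is pro-open.
\end{Lem}

\begin{proof}
We must show that $\supp E$ is stable under generization. The hypothesis is stable under pullback. So we may assume that $X$ is the spectrum of a valuation ring $R$ whose closed point lies in $\supp E$, and we have to show that $\supp E=X$.

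Let $\Sigma$ be the set of primes all of whose specializations lie in $\supp E$. Their intersection $\gp$ lies in the constructible closure of~$\Sigma$, and each strictly larger prime contains a member of~$\Sigma$. So $\gp$ is the least element of~$\Sigma$. Suppose that $\gp\ne0$, and replace $R$ by~$R_\gp$. The hypothesis gives $t\in\gp$ such that $R/tR$ is $E$-local. Then all $R/t^mR$ are $E$-local, and so is their limit~$\hat R$. Therefore $\supp E$ contains the image of $\Spec\hat R$. This image contains the primes containing~$t$. It also contains the prime $\gq=\bigcap_mt^mR$, because $R/\gq$ embeds in~$\hat R$. These are all the specializations of~$\gq$. So $\gq\in\Sigma$, contradicting $\gq\subsetneq\gp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:standard}]
(i)$\Rightarrow$(ii). Apply Theorem~\ref{thm:structure} to the tt-ring $f_*\cO_V$. After an $h$-cover, $V$ is a finite disjoint union of schemes $V_i$ with at most one point in each geometric fibre. Being \'etale, the $V_i$ are open in the base, and $A$ becomes $\prod_i\cO_{W\cap V_i}$.

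(ii)$\Rightarrow$(iii). This follows from \eqref{eq:sigma} and Lemma~\ref{lem:descent}\,(b).

(iii)$\Rightarrow$(ii). Condition (iii) is stable under pullback. By Theorem~\ref{thm:structure} we may assume $A=E_1\times\dots\times E_n$ with the $E_i$ idempotent. Put $W_i=\supp E_i$.

Let $x\in W_i$, and work over $R=\cO_{X,x}$. Put $S=\{j\mid x\in W_j\}$ and $d=|S|$. The idempotent ring $\sigma_d(E_1,\dots,E_n)$ is finite and its support contains the closed point, so it is~$\unit$. Any $d$-element set other than $S$ contains an index outside~$S$. Hence $E_i\vee E'=\unit$, where $E'=\bigvee_{j\notin S}E_j$. The ring $E'$ vanishes over $k(x)$, hence over $R/J$ for a finitely generated proper ideal~$J$. So $E_i$ pulls back to the unit over $R/J$. By Lemma~\ref{lem:generize}, $W_i$ is pro-open.

Back on $X$, we have $E_i\le\cO_{W_i}$ by~\eqref{eq:leq}. Moreover
\[
\sigma_d(E_1,\dots,E_n)=\sigma_d(\cO_{W_1},\dots,\cO_{W_n})\qquad\text{for all }d\ge1,
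\]
since both sides are finite and have the same support. So a lattice homomorphism $\lambda$ to $\{0,1\}$ takes the value $1$ on as many of the $E_i$ as of the~$\cO_{W_i}$. This forces $\lambda(E_i)=\lambda(\cO_{W_i})$ for each~$i$. Such homomorphisms separate the elements of a distributive lattice, so $E_i=\cO_{W_i}$.

(ii)$\Rightarrow$(i). An idempotent of $\cO_W$ comes from an open and closed subset of a quasi-compact open neighbourhood of~$W$. So condition (ii) passes to factors, as well as to pullbacks. Using (ii)$\Rightarrow$(iii) for $d=1$ and Lemma~\ref{lem:degree}\,(a), we get:
\begin{equation}
\label{eq:factors}
\text{every factor of degree $\le1$ of a pullback of $A$ is a finite idempotent ring.}
\end{equation}
We construct $V$ in four steps.

\smallbreak
\emph{Step 1: isolating a point.} Let $R$ be a strict henselization of~$X$, with residue field~$k$, and let $a\in A(k)$. We claim that there is $e\in\Idem(A_R)$ such that $a(e)=1$ and $eA_R$ has degree $\le1$.

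There is a proper surjective $X'\to\Spec R$ of finite presentation on which $A$ is Zariski-locally a product of rings~$\cO_{W_i}$. Let $T$ be $X'$ or $X'\times_RX'$, and let $T_0$ be its closed fibre. Let $G$ be the Zariski sheaf on $T$ with $G(N)=\Idem(A_N)$ for quasi-compact open~$N$. Its stalk at $t$ is $\Idem(A_{\cO_{T,t}})$.

For $t\in T_0$ there is a unique $e_t\in G_t$ which cuts out a factor $\cO_{T,t}$ and on which $a\otimes_kk(t)$ takes the value~$1$. Indeed, if $e_t'$ is another, then $e_te'_t$ is a nonzero idempotent in both of these local factors, so $e_t=e_te'_t=e'_t$. For existence, write $A_N=\prod_i\cO_{W_i}$ on a neighbourhood $N$ of~$t$, with idempotents~$\epsilon_i$. The functions $a(\epsilon_i)$ partition $N\cap T_0$ into open subsets. The $i$-th one lies in~$W_i$, and on it we can take for $e_t$ the germ of~$\epsilon_i$. This also shows that $(e_t)$ is a section of $G|_{T_0}$.

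For a proper scheme over a henselian local ring, restriction to the closed fibre is bijective on global sections of any Zariski sheaf \cite[Tag 0A0B]{Stacks}. So there is a unique $e_T\in\Idem(A_T)$ with these germs. By uniqueness, both pullbacks of $e_{X'}$ to $X'\times_RX'$ agree. Hence $e_{X'}$ descends to some $e\in\Idem(A_R)$, by Lemma~\ref{lem:descent}\,(a). We have $a(e)=1$. Every point of $X'$ specializes into the closed fibre, so all fibres of $eA_R$ have dimension one.

\smallbreak
\emph{Step 2: an \'etale chart.} Fix $x\in X$, and apply Step~1 at $x$ to each of the finitely many points~$a$. By Lemma~\ref{lem:degree}\,(b), the resulting idempotents $e_a$ are defined on a common affine \'etale neighbourhood $(N,u)$ of~$x$, where they cut out factors of degree $\le1$. The support of the factor of $A_N$ cut out by $\prod_a(1-e_a)$ misses~$u$. So it misses a constructible set containing~$u$, whose image in $X$ is constructible and contains~$x$. Finitely many such images cover~$X$, by compactness of the constructible topology.

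Taking a disjoint union, we obtain a separated \'etale $U\to X$ and $e\in\Idem(A_U)$ with $eA_U$ of degree $\le1$. By \eqref{eq:factors}, $eA_U=\cO_W$ for a pro-open $W\subseteq U$. Let $\bar x$ be a geometric point of~$X$. At each lift $u$ of $\bar x$ to~$W$, the fibre of $e$ is the characteristic function of a point $\pi(u)\in A(\bar x)$. By construction, every point of $A(\bar x)$ has this form.

\smallbreak
\emph{Step 3: gluing.} Let $p_1,p_2:U\times_XU\to U$ be the projections. The product $p_1^*e\cdot p_2^*e$ is an idempotent of the ring $p_1^*\cO_W$. After shrinking $U$ to a quasi-compact open neighbourhood of~$W$, it is given by an open and closed subscheme $Q\subseteq U\times_XU$. For lifts $u,u'$ of $\bar x$ to~$W$, we have $(u,u')\in Q$ if and only if $\pi(u)=\pi(u')$.

Consider the loci where $Q$ fails to be reflexive, symmetric or transitive, and the locus in $Q$ where the fibres of $p_1^*e$ and $p_2^*e$ differ. Each is closed in the constructible topology of a fibre power of $U$ over~$X$, the last by Lemma~\ref{lem:fibres}\,(b). Each misses the corresponding fibre power of~$W$. By compactness, they all become empty after shrinking $U$ around $W$ again. Then $Q$ is an \'etale equivalence relation, and $p_1^*e=p_2^*e$ on~$Q$ by Lemma~\ref{lem:fibres}\,(a).

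The algebraic space $V=U/Q$ is quasi-compact and \'etale over~$X$, and separated over $X$ because $Q$ is closed. It is therefore a scheme \cite[Tag 03XX]{Stacks}. Let $f:V\to X$ be its structure map. The idempotent $e$ descends to $\bar e\in\Idem(A_V)$, and $\bar eA_V=\cO_{\bar W}$ for a pro-open $\bar W\subseteq V$, by~\eqref{eq:factors}. The map $\pi$ induces a bijection from the lifts of $\bar x$ to $\bar W$ onto~$A(\bar x)$.

\smallbreak
\emph{Step 4: comparison.} It remains to show that the ring map $A\to f_*(\bar eA_V)=f_*\cO_{\bar W}$ is an isomorphism. Its formation commutes with base change, as $f$ is flat. After an $h$-cover, $V$ is a finite disjoint union of opens of~$X$, as in (i)$\Rightarrow$(ii). By Lemmas~\ref{lem:descendable} and~\ref{lem:strata}, we may then assume that $V$ is a finite disjoint union of copies of~$X$. Our map becomes $A\to\prod_j\bar e_jA$ for idempotents $\bar e_j$ of~$A$. Each point of each $A(\bar x)$ takes the value $1$ on exactly one~$\bar e_j$. By Lemma~\ref{lem:fibres}\,(a), the $\bar e_j$ are orthogonal with sum~$1$, as required.
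\end{proof}

\begin{Cor}
\label{cor:TC}
For a quasi-compact and quasi-separated scheme~$X$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $X$ satisfies the telescope conjecture.
\item Every tt-ring in $\D(X)$ is standard.
\item Every separable ring in $\D(X)$ is isomorphic to $f_*(\mathcal A\otimes\cO_W)$, where $f:V\to X$ is separated \'etale, $W\subseteq V$ is pro-open, and $\mathcal A$ is an Azumaya algebra in $\D(V)$ whose unit has a retraction.
\end{enumerate}
\end{Cor}

\begin{proof}
Under (i), condition (iii) of Theorem~\ref{thm:standard} always holds. Conversely, that condition for $d=1$ shows that a standard idempotent ring is finite. So (i)$\Leftrightarrow$(ii). The ring in (iii) has centre $f_*\cO_W$, so (iii)$\Rightarrow$(ii).

Assume (ii). By Theorem~\ref{thm:structure}, a separable ring is $f_*$ of a separable Azumaya $\cO_W$-algebra whose unit has a retraction. This algebra is compact over~$\cO_W$. The category of compact $\cO_W$-modules is the filtered colimit of the categories of perfect complexes on the quasi-compact opens $U\supseteq W$. The ring structure, separability section, retraction and Azumaya isomorphism involve finitely many maps and equations. So they are defined over some~$U$, which we take as the new~$V$.
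\end{proof}

For any $X$, we can single out the tt-rings of Balmer's theorem. Call a tt-ring $A$ \emph{finitely presented} if the functor $R\mapsto A(R)$ preserves filtered colimits of ordinary commutative rings over~$X$. The idempotent case of the next result is close to a theorem of Bhatt and Halpern-Leistner \cite[Thm.\,2.3]{BHL17}, who describe quasi-compact opens as compact localizations of~$\cO_X$. Full faithfulness is a case of a result of Lurie recalled there.

\begin{Thm}
\label{thm:fp}
Let $X$ be a quasi-compact and quasi-separated scheme. The functor $(f:V\to X)\mapsto f_*\cO_V$ is an anti-equivalence from quasi-compact separated \'etale $X$-schemes to finitely presented tt-rings in~$\D(X)$.
\end{Thm}

\begin{proof}
Let $A=f_*\cO_V$. The idempotents of $A_T$ are the open and closed subschemes of $V\times_XT$. Those occurring in \eqref{eq:points} are the ones with a single point in each geometric fibre, that is, the graphs of $X$-morphisms $T\to V$. So $A(T)=\Hom_X(T,V)$. Hence $A$ is finitely presented, and the functor is fully faithful by adjunction.

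Next let $E$ be a finitely presented idempotent ring. Each $x\in\supp E$ lies in a finitely presented locally closed subscheme $Y$ with $E(Y)\ne\varnothing$, that is, with $E_Y=\cO_Y$. So $U=\supp E$ is open and closed in the constructible topology, and finitely many such $Y$ cover it. By Lemma~\ref{lem:generize} it is stable under generization, so it is a quasi-compact open. The map $\cO_U\to E$ of \eqref{eq:leq} is an isomorphism, by Lemma~\ref{lem:strata} applied on~$U$.

Now let $A$ be any finitely presented tt-ring. Its pullbacks and their factors are finitely presented too. By Theorem~\ref{thm:structure} and the previous paragraph, $A$ satisfies condition (ii) of Theorem~\ref{thm:standard}. So $A\cong f_*\cO_W$. The diagonal is open and closed in $V\times_XV$, so $\cO_W$ is a factor of~$A_V$. By the previous paragraph again, $W$ is a quasi-compact open of~$V$.
\end{proof}

\begin{Cor}
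A finitely presented morphism $f:Y\to X$ is separated and \'etale if and only if $f_*\cO_Y$ is separable and $f_*:\D(Y)\to\D(X)$ is conservative.
\end{Cor}

\begin{proof}
Necessity is \cite[Thm.\,3.5 and Rem.\,3.8]{Bal16}. Conversely, put $A=f_*\cO_Y$. Conservativity and the projection formula give $\D(Y)\simeq A\MMod$ as symmetric monoidal $\infty$-categories under~$\D(X)$. Morphisms of schemes $T\to Y$ correspond to colimit-preserving symmetric monoidal functors $\D(Y)\to\D(T)$, by \cite[Thm.\,1.5]{Bha16}. So $\Hom_X(T,Y)=A(T)$. Thus $A$ is finitely presented, and $Y$ represents the same functor as the scheme $V$ given by Theorem~\ref{thm:fp}.
\end{proof}

\section{A separable extension with no \'etale model}
\label{se:example}

When the telescope conjecture fails, one might hope to repair Neeman's statement by allowing all smashing localizations of~$\D(V)$. This does not work: a smashing localization followed by an \'etale extension cannot always be rewritten in the other order.

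Let $k$ be a field and $\ell$ a prime invertible in~$k$. Let $O=k[t^q\mid q\in\mathbb Q_{\ge0}]$, and let $\gn\subset O$ be the ideal generated by the $t^q$ with $q>0$. Flat idempotent ideals of this kind underlie Keller's example~\cite{Kel94}. Consider the ordinary commutative rings
\[
R=k+\gn[x]\ \subset\ S=k+\gn[x^{\pm1}]\qquad\text{and}\qquad A=S[z^{\pm1}]/(z^\ell-1-t/x).
\]

\begin{Thm}
\label{thm:example}
The ring $R$ is a normal domain and $A$ is a tt-ring in~$\D(R)$. There is no separated \'etale morphism $f:V\to\Spec R$ with an idempotent ring $E$ in $\D(V)$ such that $A\cong f_*E$.
\end{Thm}

\begin{proof}
The ring $R$ has the same fraction field $K$ as the normal domain $O[x]$. An element of $O[x]$ which is integral over $R$ has constant image in $k[x]$, so it lies in~$R$. Thus $R$ is normal.

The ideal $\gm=\gn[x]=\bigcup_{q>0}t^qR$ is flat over~$R$, and $\gm\otimes_RS=\bigcup_{q>0}t^qS$ is the ideal $\gm'=\gn[x^{\pm1}]$ of~$S$. So the derived tensor product $k\otimes_RS$ is $S/\gm'=k$. As an $R$-module, $\gm'$ is the colimit of $\gm$ along multiplication by~$x$. Since $x$ acts invertibly on $\gm\otimes_RS=\gm'$, we get $\gm'\otimes_RS=\gm'$ as well. Hence $S\otimes_RS=S$, and $S$ is idempotent in~$\D(R)$. It follows that $A\otimes_RA=A\otimes_SA$. As $A$ is \'etale over~$S$, it is a tt-ring in~$\D(R)$.

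Let $\gp=x\,\gn[x]$, a prime of $R$ contained in~$\gm$. Then $R_\gp=\Frac(O)[x]_{(x)}$ is a discrete valuation ring, for which $1+t/x$ has valuation~$-1$. So $L=A\otimes_RK$ is a field of degree $\ell$ over~$K$, totally ramified at~$\gp$. Being flat over~$S$, the ring $A$ is a domain with fraction field~$L$. It has a point $a$ over~$\gm$, given by $\gm'\mapsto0$ and $z\mapsto1$.

Suppose that $A\cong f_*E$. By the proof of Theorem~\ref{thm:fp}, the ring map $f_*\cO_V\to A$ comes from an $R$-morphism $u:\Spec A\to V$. The only idempotent rings over a field are $0$ and the field itself. So over~$K$, our ring map is the projection of the \'etale $K$-algebra $\cO(V_K)$ onto a factor. Thus $u$ sends the generic point to a point $\eta\in V_K$ with residue field~$L$.

The point $v=u(a)$ is a specialization of $\eta$ lying over~$\gm$. Since $V$ is \'etale over a normal scheme, $\cO_{V,v}$ is a domain, and its fraction field is $k(\eta)=L$. It is faithfully flat over~$R_\gm$, so it has a prime above~$\gp$. The localization at this prime is a discrete valuation ring of $L$ which is unramified over~$R_\gp$. This contradicts total ramification.
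\end{proof}

\section{The compact objects of a separable extension}
\label{se:NT}

Let $\cat S$ be a compactly generated triangulated category, in the setting of~\cite{Bal16}, and let $\bbA$ be a separable exact monad on $\cat S$ which preserves coproducts. Put $\cat T=\bbA\MMod_{\cat S}$, with free functor $F$ and forgetful functor~$U$. By \cite[Thm.\,4.2]{Bal16}, $\cat T$ is compactly generated and $\cat T^c$ is the thick subcategory generated by $F(\cat S^c)$. The same theorem shows that direct summands suffice \emph{if $\bbA$ preserves compact objects}. That hypothesis fails for most of the monads above, and it can be dropped.

\begin{Prop}
Every compact object of $\cat T$ is a direct summand of $F(c)$ for some $c\in\cat S^c$. Thus $\cat T^c$ is the idempotent completion of the category with objects those of $\cat S^c$ and morphism groups $\Hom_{\cat S}(c,\bbA c')$.
\end{Prop}

\begin{proof}
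Let $y\in\cat T^c$. By separability, the counit $FUy\to y$ has a section~$s$. The functor $H=\Hom_{\cat T}(y,F(-))$ on $\cat S$ is homological and preserves coproducts. Any such functor is the composite of the restricted Yoneda functor with an exact, coproduct-preserving functor on $\cat S^c$-modules \cite[\S\,2]{Kra00}. So $H(Uy)$ is the union of the images of the $H(c)$, over all maps $c\to Uy$ with $c$ compact. In particular $s$ factors through some~$F(c)$, and so does the identity of~$y$.
\end{proof}

\begin{Cor}
If $f:V\to X$ is separated and \'etale, then every perfect complex on $V$ is a direct summand of the pullback of a perfect complex on~$X$.\qed
\end{Cor}

\end{document}
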